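# Adaptivity does not help to estimate Max-Cut: a tight Ω(ε⁻⁴) query lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that estimating the maximum cut of an $n$-vertex graph to within $\varepsilon n^2$ requires $\Omega(\min\{n^2,\varepsilon^{-4}\})$ adjacency-matrix queries, even for adaptive algorithms. The best previous adaptive bound was $\Omega(\varepsilon^{-3})$. Our bound matches recent upper bounds, and so determines the query complexity of this problem up to a constant factor. The same lower bound holds for estimating the eigenvalues of a bounded matrix, where it is optimal up to logarithmic factors.

We start from an idea of Castillo and Orbanz: the likelihood ratio of a block model with two nearly identical classes is controlled by a Rademacher chaos. We show that this remains true when the observed pairs are chosen adaptively.

## 1. Introduction

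An algorithm is given an unknown graph $G$ on $[n]$. A query asks whether a given pair is an edge. The algorithm may be randomized, and it may be *adaptive*, meaning that each query may depend on the earlier answers. It *estimates* a parameter to within $\Delta$ if, on every input, its error is at most $\Delta$ with probability at least $2/3$. We count queries in the worst case.

How many queries are needed to estimate $\operatorname{MaxCut}(G)$ to within $\varepsilon n^2$? This was one of the first problems studied in graph property testing.

### 1.1 Previous results

**Upper bounds.** Goldreich, Goldwasser and Ron [GGR] used $\tilde O(\varepsilon^{-7})$ queries. Alon, Fernandez de la Vega, Kannan and Karpinski [AFKK] showed that a random induced subgraph on $\tilde O(\varepsilon^{-4})$ vertices suffices. Rudelson and Vershynin [RV] and Mathieu and Schudy [MS] removed the logarithm. In 2026, He [He], Bender and Krauthgamer [BK], and Bei and Wu [BW] reduced the sample to $O(\varepsilon^{-2})$ vertices, which gives $O(\varepsilon^{-4})$ queries.

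**Lower bounds.** He [He] proved $\Omega(\varepsilon^{-4})$ for non-adaptive algorithms and $\Omega(\varepsilon^{-3})$ for adaptive algorithms. The query complexity was thus known only to lie between $\varepsilon^{-3}$ and $\varepsilon^{-4}$. The non-adaptive bound does not settle the question, because adaptivity saves polynomial factors for some other problems in this model [GR].

**Eigenvalues.** Bhattacharjee, Dexter, Drineas, Musco and Ray [BDDMR] asked how many entries of a symmetric matrix with entries in $[-1,1]$ must be read to estimate its eigenvalues to within $\varepsilon n$. Swartworth and Woodruff [SW] gave an algorithm with $\tilde O(\varepsilon^{-4})$ queries and noted a nearly matching non-adaptive lower bound. The best adaptive bound we know of is the $\Omega(\varepsilon^{-3})$ that follows from the argument of [He]. The adaptive lower bound of Menand, Waingarten and Woodruff [MWW] concerns a different error guarantee and, as they note, does not apply to this model.

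### 1.2 New results

The *sign matrix* $A$ of $G$ has $A_{ij}=-1$ if $ij$ is an edge, and $A_{ij}=1$ otherwise, including on the diagonal.

**Theorem 1.** *Let $n\ge10^6$ and $0<\varepsilon\le10^{-3}$. Every adaptive randomized algorithm that estimates $\operatorname{MaxCut}(G)$ to within $\varepsilon n^2$ makes more than*
$$10^{-12}\min\{n^2,\varepsilon^{-4}\}$$
*queries. The same bound holds for estimating*

- *the distance to bipartiteness, the maximum or minimum bisection, the correlation-clustering cost of $A$, or the cut norm of $A$, to within $\varepsilon n^2$;*
- *the largest eigenvalue or the spectral norm of $A$, to within $\varepsilon n$.*

*For Max-$k$-Cut with $k\ge2$, $n\ge10^6k^2$ and $\varepsilon\le10^{-3}/k$, the bound holds with $10^{-14}k^{-4}$ in place of $10^{-12}$.*

The matching upper bounds are due to others, and we use them only to deduce the next corollary:

- $O(\varepsilon^{-4})$ queries suffice to estimate Max-Cut and Boolean Max-2CSP to within $\varepsilon n^2$ [He].
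- The subgraph induced on $O(\varepsilon^{-2}\log 2k)$ random vertices suffices to estimate Max-$k$-Cut to within $\varepsilon n^2$ [BK].
- A random principal submatrix of dimension $O(\varepsilon^{-2}\log^2(1/\varepsilon))$ suffices to estimate all eigenvalues of a symmetric matrix with entries in $[-1,1]$ to within $\varepsilon n$ [SW].

Max-Cut is a Boolean Max-2CSP. The distance to bipartiteness equals $|E(G)|-\operatorname{MaxCut}(G)$, and $|E(G)|$ can be estimated with $O(\varepsilon^{-2})$ queries. We therefore obtain the following.

**Corollary.** *In the ranges of Theorem 1, the query complexity of estimating each of Max-Cut, Max-$k$-Cut for fixed $k$, Boolean Max-2CSP, and the distance to bipartiteness is $\Theta(\min\{n^2,\varepsilon^{-4}\})$. The same holds for eigenvalue estimation, up to a factor polylogarithmic in $1/\varepsilon$.*

Theorem 1 follows from a statement about the two-class stochastic block model. For $\sigma\in\{\pm1\}^n$ and $S\subseteq[n]$, write $\sigma_S=\prod_{i\in S}\sigma_i$. For $0\le\theta<1$, define a law $P_\theta$ on graphs as follows. Draw $\sigma$ uniformly. Then draw the entries $A_{ij}\in\{\pm1\}$, $i<j$, independently with means $\theta\sigma_i\sigma_j$. In particular, $P_0$ is $G(n,1/2)$.

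**Theorem 2.** *Let $n\ge2$ and $0<\theta<1$. Every adaptive randomized algorithm that makes at most $m\le2^{-11}\theta^{-4}$ queries satisfies*
$$|P_\theta(\text{accept})-P_0(\text{accept})|\le6\theta^2\sqrt m<1/7 .$$

We call the left side the *advantage* of the algorithm. Section 6 shows that the threshold $\theta^{-4}$ is sharp, and finds the corresponding threshold for hypergraphs.

### 1.3 The idea

Castillo and Orbanz [CO, Theorem 1] compare $P_\theta$ with $P_0$ when the whole graph is observed. They introduce two independent copies of the hidden signs and bound the second moment of the likelihood ratio $L$ by the Laplace transform of a Rademacher chaos. For a fixed set $Q$ of observed pairs, their computation reads
$$\mathbb E_0L^2=\mathbb E_\sigma\prod_{e\in Q}(1+\theta^2\sigma_e)\le\mathbb E_\sigma\exp\Big(\theta^2\sum_{e\in Q}\sigma_e\Big).\tag{1}$$
The chaos $\sum_{e\in Q}\sigma_e$ has typical size $\sqrt{|Q|}$, so $L$ stays close to $1$ until $|Q|$ is of order $\theta^{-4}$. The non-adaptive bound of [He] uses the same pair of distributions and the same identity.

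For an adaptive algorithm the identity in (1) fails. An answer cannot be averaged out separately, because the later queries depend on it. Our main tool, Theorem 4, replaces (1). It bounds the *sixth* moment of the adaptive likelihood ratio using the non-adaptive expression in (1), with $16\theta^2$ in place of $\theta^2$.

To prove it, we follow all Fourier coefficients of the likelihood as the queries arrive. We divide the sixth power of each one by the corresponding Fourier coefficient of $\prod_e(1+16\theta^2\sigma_e)$, and sum. Whichever pair is queried next, the growth of the denominators offsets the expected growth of the numerators, up to a factor $1+O(\theta^4)$.

Following Fourier coefficients through a sequential process has been used in streaming lower bounds, for example by Kapralov and Krachun [KK]. Reducing a moment bound to a two-point inequality is the pattern of Bonami's proof of hypercontractivity (see [OD]). The weighted sum and the inequality below are, to our knowledge, new.

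## 2. A two-point inequality

**Lemma 3.** *Let $0<\theta\le1/4$ and $\kappa=16\theta^2$, and let $X$ be a uniform random sign. For all real $a,b$ and all $x,y>0$,*
$$\mathbb E\left[\frac{(a+\theta Xb)^6}{x+\kappa y}+\frac{(b+\theta Xa)^6}{y+\kappa x}\right]\le(1+\kappa^2)\left(\frac{a^6}{x}+\frac{b^6}{y}\right).$$

*Proof.* Put
$$u=x+\kappa y,\qquad v=y+\kappa x,\qquad\alpha=a^2/u,\qquad\beta=b^2/v .$$
Since $\kappa\le1$, we have $\kappa v\le u$ and $\kappa u\le v$. Therefore
$$\frac{a^4b^2}{u}=uv\,\alpha^2\beta,\qquad
\frac{a^2b^4}{u}=v^2\alpha\beta^2\le\frac{uv}{\kappa}\,\alpha\beta^2,\qquad
\frac{b^6}{u}=\frac{v^3}{u}\,\beta^3\le\frac{uv}{\kappa^2}\,\beta^3 .$$
Insert these in the expansion
$$\mathbb E(a+\theta Xb)^6=a^6+15\theta^2a^4b^2+15\theta^4a^2b^4+\theta^6b^6 .$$
Since $\theta^2/\kappa=1/16$, we get
$$\frac{\mathbb E(a+\theta Xb)^6}{u}\le\frac{a^6}{u}+\theta^2uv\left(15\alpha^2\beta+\frac{15}{16}\alpha\beta^2+\frac{1}{256}\beta^3\right).$$
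The second term in the lemma satisfies the symmetric bound.

Add the two bounds. We have $\alpha^2\beta+\alpha\beta^2\le\alpha^3+\beta^3$ for $\alpha,\beta\ge0$, and $15+\frac{15}{16}+\frac1{256}<16$. So the left side of the lemma is at most
$$\frac{a^6}{u}+\frac{b^6}{v}+\kappa uv(\alpha^3+\beta^3)
=a^6\,\frac{u+\kappa v}{u^2}+b^6\,\frac{v+\kappa u}{v^2}.$$
Finally,
$$x(u+\kappa v)=(1+\kappa^2)x^2+2\kappa xy\le(1+\kappa^2)u^2 .$$
Thus $(u+\kappa v)/u^2\le(1+\kappa^2)/x$. By symmetry, $(v+\kappa u)/v^2\le(1+\kappa^2)/y$. ∎

## 3. From adaptive to non-adaptive queries

We work with general noisy parity queries. A *strategy* of depth $m$ chooses nonempty sets $e_1,\dots,e_m\subseteq[n]$ and receives answers $X_1,\dots,X_m\in\{\pm1\}$. Each $e_t$ is a deterministic function of $X_1,\dots,X_{t-1}$.

Under the *null law*, the answers are independent uniform signs. We write $\mathbb E_0$ for expectation under this law. Under the *planted law*, a hidden $\sigma\in\{\pm1\}^n$ is drawn uniformly, and
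$$\Pr(X_t=\xi\mid\sigma,X_1,\dots,X_{t-1})=\frac{1+\theta\xi\sigma_{e_t}}2,\qquad \xi\in\{\pm1\}.$$
By the chain rule, the likelihood ratio of the answer sequence is
$$L=\mathbb E_\sigma\prod_{t=1}^m(1+\theta X_t\sigma_{e_t}).$$
Here and below, $\mathbb E_\sigma$ averages over uniform $\sigma$ with the queries and answers held fixed. For $\kappa\ge0$, define
$$Z_\kappa(e_1,\dots,e_m)=\mathbb E_\sigma\prod_{t=1}^m(1+\kappa\sigma_{e_t}).$$
Every monomial in $\sigma$ has mean $0$ or $1$, so expanding the product shows that $Z_\kappa\ge1$.

**Theorem 4.** *Let $0<\theta\le1/4$ and $\kappa=16\theta^2$. Every strategy of depth $m$ satisfies*
$$\mathbb E_0\left[\frac{L^6}{Z_\kappa(e_1,\dots,e_m)}\right]\le(1+\kappa^2)^m .$$

*Proof.* Fix $\delta>0$; it serves only to keep denominators positive. For $0\le t\le m$ and $S\subseteq[n]$, set
$$f_t(S)=\mathbb E_\sigma\Big[\sigma_S\prod_{s\le t}(1+\theta X_s\sigma_{e_s})\Big],$$
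$$g_t(S)=\mathbb E_\sigma\Big[\sigma_S\prod_{s\le t}(1+\kappa\sigma_{e_s})\Big]+\delta(1+\kappa)^t .$$
Then $f_0(S)=\mathbf 1\{S=\emptyset\}$ and $g_0(S)=\mathbf 1\{S=\emptyset\}+\delta$. Since $\sigma_S\sigma_e=\sigma_{S\triangle e}$,
$$\begin{aligned}
f_t(S)&=f_{t-1}(S)+\theta X_t\,f_{t-1}(S\triangle e_t),\\
g_t(S)&=g_{t-1}(S)+\kappa\,g_{t-1}(S\triangle e_t).
\end{aligned}\tag{2}$$
In particular, every $g_t(S)$ is positive. Define
$$\Phi_t=\sum_{S\subseteq[n]}\frac{f_t(S)^6}{g_t(S)} .$$

Work under the null law and condition on $X_1,\dots,X_{t-1}$. This fixes $e_t$, $f_{t-1}$ and $g_{t-1}$, while $X_t$ remains a uniform sign. Because $e_t$ is nonempty, the subsets of $[n]$ split into pairs $\{S,S\triangle e_t\}$. Apply Lemma 3 to each pair, with
$$a=f_{t-1}(S),\quad b=f_{t-1}(S\triangle e_t),\quad x=g_{t-1}(S),\quad y=g_{t-1}(S\triangle e_t).$$
Summing over the pairs and using (2) gives
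$$\mathbb E_0[\Phi_t\mid X_1,\dots,X_{t-1}]\le(1+\kappa^2)\,\Phi_{t-1}.$$

Since $\Phi_0=1/(1+\delta)\le1$, it follows that $\mathbb E_0\Phi_m\le(1+\kappa^2)^m$. All terms of $\Phi_m$ are nonnegative, and the term $S=\emptyset$ equals
$$\frac{L^6}{Z_\kappa(e_1,\dots,e_m)+\delta(1+\kappa)^m}.$$
Keep only this term and let $\delta\to0$. ∎

The sixth moment controls the advantage. For $L\ge0$,
$$L^6-6L+5=(L-1)^2(L^4+2L^3+3L^2+4L+5)\ge5(L-1)^2 .$$
Since $\mathbb E_0L=1$, the advantage of any test based on the answers is at most
$$\frac12\,\mathbb E_0|L-1|\le\frac12\sqrt{\mathbb E_0(L-1)^2}\le\frac12\sqrt{\frac{\mathbb E_0L^6-1}{5}} .\tag{3}$$

## 4. The block model: proof of Theorem 2

It remains to bound $Z_\kappa$ for an arbitrary fixed query graph. This is the standard Rademacher chaos estimate, which [CO] apply to the complete graph. We include a proof with explicit constants.

**Lemma 5.** *If $e_1,\dots,e_m$ are distinct pairs, $\kappa\ge0$ and $\kappa^2m\le1/8$, then $Z_\kappa(e_1,\dots,e_m)\le\exp(\kappa^2m)$.*

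*Proof.* Let $M$ be the adjacency matrix of the graph with edges $e_1,\dots,e_m$, and let $Y(z)=\frac12z^\top Mz$. Then $Y(\sigma)=\sum_t\sigma_{e_t}$, and $Z_\kappa\le\mathbb E_\sigma e^{\kappa Y(\sigma)}$.

The eigenvalues $\lambda_i$ of $M$ satisfy $\sum_i\lambda_i=0$ and $\sum_i\lambda_i^2=2m$. In particular $|\kappa\lambda_i|\le1/2$. Let $\gamma$ be a standard Gaussian vector in $\mathbb R^n$. Using $-\ln(1-s)\le s+s^2$ for $|s|\le1/2$, we get
$$\mathbb E\,e^{\pm\kappa Y(\gamma)}=\prod_i(1\mp\kappa\lambda_i)^{-1/2}\le\exp(\kappa^2m).$$

The polynomial $Y$ has nonnegative coefficients. The mean of any monomial in $\sigma$ is at most the mean of the same monomial in $\gamma$. Hence $\mathbb E\,Y(\sigma)^j\le\mathbb E\,Y(\gamma)^j$ for every $j$. We may sum the exponential series term by term, because $\mathbb E\,e^{\kappa|Y(\gamma)|}<\infty$. This gives $\mathbb E\,e^{\kappa Y(\sigma)}\le\mathbb E\,e^{\kappa Y(\gamma)}$. ∎

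*Proof of Theorem 2.* By averaging over the algorithm's random choices, it suffices to treat deterministic algorithms. We may assume that $1\le m\le\binom n2$. By remembering answers and adding unused queries, we may also assume that the algorithm queries exactly $m$ distinct pairs.

Under $P_0$ and $P_\theta$, the answers then have the null and planted laws of Section 3. The hypothesis $\theta^4m\le2^{-11}$ gives $\theta\le1/4$ and $\kappa^2m\le1/8$, where $\kappa=16\theta^2$.

Lemma 5 applies to every sequence of queries that the algorithm can produce. So Theorem 4 gives
$$\mathbb E_0L^6\le e^{\kappa^2m}(1+\kappa^2)^m\le\exp(512\,\theta^4m)\le1+640\,\theta^4m .$$
The last step uses $e^s\le1+\frac54s$ for $0\le s\le\frac14$. By (3), the advantage is at most
$$\tfrac12\sqrt{128\,\theta^4m}\le6\theta^2\sqrt m\le6\cdot2^{-11/2}<1/7 .\qquad∎$$

## 5. Estimation: proof of Theorem 1

Put
$$\eta=\max\{\varepsilon,n^{-1/2}\},\qquad\text{so that}\qquad\eta^{-4}=\min\{n^2,\varepsilon^{-4}\}\quad\text{and}\quad\eta\le10^{-3}.$$
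We show that each parameter in Theorem 1 separates $P_0$ from $P_\theta$ when $\theta$ is a suitable multiple of $\eta$.

### 5.1 A typical event

For $0\le\theta<1$, draw $(\sigma,A)$ as in the definition of $P_\theta$, and write
$$A=\theta\sigma\sigma^\top+W .$$
Let $\|\cdot\|$ denote the spectral norm and $\mathbf 1$ the all-ones vector. We claim that, with probability at least $0.99$,
$$\|W\|\le7\eta n\qquad\text{and}\qquad|\mathbf 1^\top\sigma|\le4\eta n .\tag{4}$$

Condition on $\sigma$, and let $W'$ be the off-diagonal part of $W$. Its entries above the diagonal are independent and centered, and each lies in an interval of length $2$. For a unit vector $z$, Hoeffding's inequality gives
$$\Pr(|z^\top W'z|\ge s)\le2e^{-s^2/4}.$$
The unit sphere has a $1/4$-net of size at most $9^n$, and $\|W'\|$ is at most twice the maximum of $|z^\top W'z|$ over this net. Taking $s=3\sqrt n$ shows that $\|W'\|\le6\sqrt n$, except with probability at most $2\cdot9^ne^{-9n/4}\le2e^{-n/20}$. In that case
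$$\|W\|\le6\sqrt n+1\le7\eta n .$$
Hoeffding's inequality also gives $|\mathbf 1^\top\sigma|\le4\sqrt n\le4\eta n$, except with probability at most $2e^{-8}$. This proves the claim.

For the rest of the section, assume (4). We call $\theta=0$ the *null case*; here $\|A\|\le7\eta n$. We call $\theta>0$ the *planted case*; here
$$(\mathbf 1^\top\sigma)^2\le\eta n^2,\qquad|\mathbf 1^\top A\mathbf 1|\le8\eta n^2,\qquad\sigma^\top A\sigma\ge(\theta-7\eta)n^2 .\tag{5}$$

### 5.2 The gaps

In the planted case, take $\theta=100\eta$ for every parameter except Max-$k$-Cut. Then $\sigma^\top A\sigma\ge93\eta n^2$.

**Max-Cut.** For $z\in\{\pm1\}^n$, the number of edges cut by $z$ satisfies
$$8\operatorname{cut}(z)=\sum_{i,j}(1-A_{ij})(1-z_iz_j)=n^2-(\mathbf 1^\top z)^2-\mathbf 1^\top A\mathbf 1+z^\top Az .$$
In the null case this is at most $n^2+14\eta n^2$ for every $z$. In the planted case, (5) shows that it is at least $n^2+84\eta n^2$ at $z=\sigma$. So the maximum cuts in the two cases differ by at least $\frac{70}8\eta n^2$.

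**Bisection.** Moving at most $2\eta n$ vertices turns $\sigma$ into a partition with parts of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. This changes the cut by at most $2\eta n^2$. So the maximum bisections differ by more than $6\eta n^2$. The minimum bisection of the complement of $G$ equals $\lfloor n^2/4\rfloor$ minus the maximum bisection of $G$. Hence the minimum and maximum versions have the same query complexity.

**Distance to bipartiteness.** This is the minimum over $z$ of the number of uncut edges, and
$$8\operatorname{uncut}(z)=n^2+(\mathbf 1^\top z)^2-\mathbf 1^\top A\mathbf 1-z^\top Az .$$
In the null case this is at least $n^2-14\eta n^2$ for every $z$. In the planted case it is at most $n^2-84\eta n^2$ at $z=\sigma$. The gap is at least $\frac{70}8\eta n^2$.

**Correlation clustering.** The cost of a partition $\mathcal C$ of $[n]$ is the number of pairs with $A_{ij}=-1$ inside a part, plus the number with $A_{ij}=1$ across parts. The parameter is the minimum cost. We have
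$$4\operatorname{cost}(\mathcal C)=n^2+\mathbf 1^\top A\mathbf 1-2\sum_{C\in\mathcal C}\mathbf 1_C^\top A\mathbf 1_C .$$
In the null case this is at least $n^2-21\eta n^2$. In the planted case, the partition given by $\sigma$ yields $n^2-\sigma^\top A\sigma\le n^2-93\eta n^2$. The gap is at least $18\eta n^2$.

**Cut norm.** This is $\max_{S,T\subseteq[n]}|\mathbf 1_S^\top A\mathbf 1_T|$. It is at most $7\eta n^2$ in the null case. In the planted case it is at least $\frac14\sigma^\top A\sigma\ge23\eta n^2$.

**Largest eigenvalue and spectral norm.** Both are at most $7\eta n$ in the null case. In the planted case both are at least $\sigma^\top A\sigma/n\ge93\eta n$.

**Max-$k$-Cut.** Here take $\theta=400k\eta$, which is at most $0.4$ under the stated hypotheses. For a partition $\mathcal C$ into at most $k$ parts,
$$4\operatorname{cut}(\mathcal C)=n^2-\sum_{C\in\mathcal C}|C|^2-\mathbf 1^\top A\mathbf 1+\sum_{C\in\mathcal C}\mathbf 1_C^\top A\mathbf 1_C .$$
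In the null case this is at most $(1-1/k)n^2+14\eta n^2$.

In the planted case, sort the vertices by $\sigma_i$ and split them into $k$ consecutive parts of sizes $\lfloor n/k\rfloor$ or $\lceil n/k\rceil$. Then
$$\sum_C|C|^2\le n^2/k+n\le n^2/k+\eta n^2 .$$
The vector $\sigma$ is constant on at least $k-1$ of the parts, so
$$\sum_C\mathbf 1_C^\top A\mathbf 1_C\ge\theta(k-1)\Big(\frac n{2k}\Big)^2-7\eta n^2\ge\frac{\theta n^2}{8k}-7\eta n^2=43\eta n^2 .$$
Hence $4\operatorname{cut}(\mathcal C)\ge(1-1/k)n^2+34\eta n^2$. The gap is at least $5\eta n^2$.

### 5.3 Conclusion

Since $\varepsilon\le\eta$, each gap exceeds twice the permitted error. Compare the output of the estimator with the midpoint of the gap. The resulting test is correct with probability at least $2/3-0.01$ under each of $P_0$ and $P_\theta$, so its advantage exceeds $0.3$.

By Theorem 2, the estimator makes more than $2^{-11}\theta^{-4}$ queries. For $\theta=100\eta$, this exceeds $10^{-12}\eta^{-4}$. For $\theta=400k\eta$, it exceeds $10^{-14}k^{-4}\eta^{-4}$. ∎

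## 6. Sharpness, and hypergraphs

Theorem 4 does not require the queries to be pairs. Fix $r\ge2$, and attach a sign $A_e$ to each $r$-subset $e$ of $[n]$. In the null model the signs are independent and uniform. In the planted model $\sigma$ is uniform, and given $\sigma$ the signs are independent with means $\theta\sigma_e$. A query reveals one sign. The case $r=2$ is the setting of Theorem 2.

**Theorem 6.** *For each $r\ge2$ there is a constant $K_r$ with the following property. If $0<\theta\le1/4$ and $n\ge K_r\theta^{-2/(r-1)}$, then the number of adaptive queries needed to distinguish the two models with advantage at least $1/3$ is*
$$\Theta_r\big(\theta^{-2r/(r-1)}\big).$$
*A non-adaptive algorithm attains this bound.*

*Proof.* For the upper bound, let $\ell\ge r$ be the least integer with $\theta^2\binom\ell r\ge16\ell$. Then $\ell\le K_r\theta^{-2/(r-1)}$ for a suitable $K_r$. Query all $m=\binom\ell r$ subsets of size $r$ of $[\ell]$, and accept if
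$$\max_{z\in\{\pm1\}^\ell}\sum_eA_ez_e\ge\theta m/2 .$$
By Hoeffding's inequality and a union bound, the test errs in the null model with probability at most $2^\ell e^{-\theta^2m/8}\le(2/e^2)^\ell<0.08$. Taking $z=\sigma$ shows that it errs in the planted model with probability at most $e^{-\theta^2m/8}<0.02$.

For the lower bound, reduce as in Section 4 to a deterministic algorithm with exactly $m\ge1$ distinct queries. Put $\kappa=16\theta^2$ and $\rho=\kappa m^{1-1/r}$. Note that $\kappa^2m\le\rho^2$.

Fix any $m$ distinct $r$-sets, and let $Y=\sum_t\sigma_{e_t}$. Then $\mathbb EY=0$, $\mathbb EY^2=m$ and $|Y|\le m$. Bonami's inequality [OD, Theorem 9.21] states that a polynomial $Y$ of degree at most $r$ in independent uniform signs satisfies
$$\|Y\|_p\le(p-1)^{r/2}\|Y\|_2\qquad\text{for all real }p\ge2 .$$
For an integer $j\ge2$, apply it with $p=2+2(j-2)/r\le j$. This gives
$$\mathbb E|Y|^j\le m^{j-p}(p-1)^{rp/2}m^{p/2}\le j^{\,j+r-2}\,m^{1+(j-2)(1-1/r)} .$$
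Suppose that $\rho\le1/(2e)$. Using $j^j/j!\le e^j$, we obtain
$$Z_\kappa\le\mathbb E\,e^{\kappa Y}\le1+\kappa^2m\sum_{j\ge2}e^jj^{r-2}\rho^{j-2}\le1+C_r\rho^2 ,$$
where $C_r$ depends only on $r$.

Theorem 4 now gives $\mathbb E_0L^6\le(1+C_r\rho^2)e^{\rho^2}$. By (3), the advantage is less than $1/3$ whenever $\rho$ is below a positive constant depending only on $r$. So advantage $1/3$ requires $m=\Omega_r(\theta^{-2r/(r-1)})$. ∎

## References

- **[AFKK]** N. Alon, W. Fernandez de la Vega, R. Kannan, M. Karpinski. Random sampling and approximation of MAX-CSPs. *J. Comput. System Sci.* 67 (2003).
- **[BDDMR]** R. Bhattacharjee, G. Dexter, P. Drineas, C. Musco, A. Ray. Sublinear time eigenvalue approximation via random sampling. *Algorithmica* 86 (2024).
- **[BK]** I. Bender, R. Krauthgamer. Optimal sample complexity for Max-Cut. arXiv:2611.03205 (2026).
- **[BW]** X. Bei, W. Wu. The optimizer's windfall: bounding hindsight gain under random restrictions. arXiv:2611.03468 (2026).
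- **[CO]** I. Castillo, P. Orbanz. Uniform estimation in stochastic block models is slow. arXiv:1703.03412 (2017).
- **[GGR]** O. Goldreich, S. Goldwasser, D. Ron. Property testing and its connection to learning and approximation. *J. ACM* 45 (1998).
- **[GR]** O. Goldreich, D. Ron. Algorithmic aspects of property testing in the dense graphs model. *SIAM J. Comput.* 40 (2011).
- **[He]** S. He. Testing MAX-CUT in the adjacency matrix model: tight non-adaptive bounds and a cubic adaptive lower bound. arXiv:2611.00682 (2026).
- **[KK]** M. Kapralov, D. Krachun. An optimal space lower bound for approximating MAX-CUT. STOC 2019; arXiv:1811.10879.
- **[MS]** C. Mathieu, W. Schudy. Yet another algorithm for dense max cut: go greedy. SODA 2008.
- **[MWW]** N. Menand, E. Waingarten, D. P. Woodruff. Dimension-free $\ell_2^2$-sampling algorithms for eigenvalue estimation. arXiv:2612.02178 (2026).
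- **[OD]** R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.
- **[RV]** M. Rudelson, R. Vershynin. Sampling from large matrices: an approach through geometric functional analysis. *J. ACM* 54 (2007).
- **[SW]** W. Swartworth, D. P. Woodruff. Tight sampling bounds for eigenvalue approximation. SODA 2025; arXiv:2411.03227.
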